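\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
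\renewcommand{\phi}{\varphi}

\begin{document}

\title[Invariant circles of every regularity]{Invariant circles of every regularity\\ for analytic twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the H\"older exponents of the invariant circles with irrational rotation number of real-analytic area-preserving twist maps: they fill the interval $[1,\infty]$. For almost every map of standard type, all these exponents occur near every KAM circle. For the standard map itself, at every non-zero parameter for which it has a KAM circle, we obtain invariant circles that are $C^\infty$ and nowhere analytic, and conjugacies to rotations of every exponent in $[0,\infty]$. The method adapts the construction of smooth Siegel disks by Avila, Buff and Ch\'eritat.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Birkhoff proved that an essential invariant circle of an area-preserving twist map is the graph of a Lipschitz function (see \cite{H}). The separatrix of the pendulum shows that nothing more is true when the rotation number is rational. Mather asked, for each class of regularity of the map, whether a circle with \emph{irrational} rotation number can fail to be $C^1$ (see \cite{Ar1}). Arnaud \cite{Ar1,Ar2} gave examples with maps of class $C^1$ and $C^2$, Avila and Fayad \cite{AF} gave a $C^1$ example with minimal dynamics, and Wang \cite{W2} has recently obtained examples with smooth maps.

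Much less is known for real-analytic maps. Wang \cite[\S1.4.2, Question~3]{W1} asks what the least regularity of an irrational circle is in this class. A circle with Diophantine rotation number on the point of breaking up cannot be very smooth, because KAM theory would make it persist; see \cite{W1,GLW} for related results. Numerically, the critical golden circle of the standard map has a H\"older exponent between $1.7$ and $2$ \cite{OP}. To our knowledge, no irrational circle of an analytic area-preserving twist map had been proved to have an exponent less than $2$, or a given finite exponent, or to be $C^\infty$ without being analytic.

We answer Wang's question in the H\"older scale. The least exponent is $1$, which is Birkhoff's bound, and all the larger ones occur too. The circles are found inside a given map, which is only required to be non-degenerate.

Let $\T=\R/\Z$ and $\A=\T\times\R$. By a \emph{twist map} we always mean a real-analytic diffeomorphism $F:(x,y)\mapsto(x',y')$ of $\A$, isotopic to the identity, preserving $dx\wedge dy$, with $\partial x'/\partial y>0$. We fix a lift to $\R^2$, also denoted by $F$.

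\begin{definition}[Non-degenerate maps]\label{def:nd}
A twist map $F$ is \emph{non-degenerate} if no analytic closed curve consists of periodic points. It is \emph{quantitatively non-degenerate} if, for all large enough $q$,
\begin{equation}\label{eq:qnd}
\dist(F^q(z),z)+|\tr DF^q(z)-2|\geq e^{-q^6}
\end{equation}
whenever the first coordinates of $z,F(z),\ldots,F^{q-1}(z)$ are at mutual distances at least $q^{-2}$ in $\T$.
\end{definition}

\begin{notation}
An \emph{invariant circle} $\Gamma$ is an invariant graph of a continuous function $u:\T\to\R$. We write $g(x)$ for the first coordinate of $F(x,u(x))$, and $\alpha$ for the rotation number of $g$.
\begin{itemize}
\item $\Gamma$ is \emph{minimal} if $\alpha\notin\Q$ and there is an increasing homeomorphism $h$ of $\R$ with $h(t+1)=h(t)+1$ and $g(h(t))=h(t+\alpha)$. Normalized by $h(0)=0$, it is unique and is called the \emph{hull function}.
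\item $\Gamma$ is a \emph{KAM circle} if moreover $\alpha$ is Diophantine and $h$ is an analytic diffeomorphism. By the twist condition $u$ is then analytic.
\item For $f:\T\to\R$ and real $s\geq0$, $\|f\|_s\in[0,\infty]$ is the $C^s$ norm (the H\"older norm if $s\notin\Z$). The \emph{exponent} of $f$ is $\reg f=\sup\{s\,;\,f\in C^s\}$.
\end{itemize}
\end{notation}

\begin{theorem}\label{thm:main}
Let $\Gamma_0$ be a KAM circle of a twist map $F$.
\begin{enumerate}
\item If $F$ is quantitatively non-degenerate, then for every $s\in[1,\infty]$ there is a minimal invariant circle such that $\reg u=s$ and $u$ is not analytic.
\item If $F$ is non-degenerate, or quantitatively non-degenerate, then for every $s\in[0,\infty]$ there is a minimal invariant circle such that $\reg(h-\id)=s$ and $h$ is not analytic. For $s=\infty$ this circle is $C^\infty$.
\end{enumerate}
These circles are $C^1$ and can be taken arbitrarily $C^1$-close to $\Gamma_0$.
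\end{theorem}

Some hypothesis is needed, as the map $(x,y)\mapsto(x+y,y)$ shows. Ours are satisfied by many maps of standard type,
\[F_\phi(x,y)=(x+y+\phi(x),\,y+\phi(x)),\]
where $\phi:\T\to\R$ is analytic with zero mean. The following is proved in Appendix~\ref{app:nd}.

\begin{proposition}\label{prop:nd}\
\begin{enumerate}
\item If $\phi$ is a non-constant trigonometric polynomial, $F_\phi$ is non-degenerate.
\item Let $\phi_0$ be analytic with zero mean, let $\eta>0$, and let $a_n,b_n$ be independent standard Gaussian variables. Then $F_\phi$ is almost surely quantitatively non-degenerate for
\[\phi(x)=\phi_0(x)+\eta\sum_{n\geq1}e^{-n^2}(a_n\cos2\pi nx+b_n\sin2\pi nx).\]
\end{enumerate}
\end{proposition}

By the KAM theorem, $F_\phi$ has KAM circles when $\phi$ is small in a complex strip. We show in Appendix~\ref{app:entire} that, for entire $\phi$, a minimal circle whose hull function is not analytic is nowhere analytic. This gives:

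\begin{corollary}\label{cor:main}\
\begin{itemize}
\item There are entire functions $\phi$, as small as we like in any given strip, such that $F_\phi$ has minimal invariant circles of every exponent in $[1,\infty]$. One of them is $C^{1+\eps}$ for no $\eps>0$, and for each $n\geq1$ one of them is $C^n$ and not $C^{n+1}$.
\item Let $\phi(x)=\frac k{2\pi}\sin2\pi x$ with $k\neq0$. Every KAM circle of the standard map $F_\phi$ is accumulated by minimal invariant circles that are $C^\infty$ and nowhere analytic. It is also accumulated by minimal circles whose hull function has any given exponent in $[0,\infty]$.
\end{itemize}
\end{corollary}

\begin{remark*}
All our circles are $C^1$. So Mather's question itself, which is listed as open for analytic maps in \cite{W2}, is not settled here. We also do not know whether the standard map is quantitatively non-degenerate.
\end{remark*}

\begin{remark*}
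Any analytic circle diffeomorphism $g$ is the dynamics on an invariant circle of $F_\phi$ for $\phi=g+g^{-1}-2\,\id$, see \cite{H}. Irregular hull functions are therefore easy to obtain if one may choose the map, but the circles obtained in this way are analytic.
\end{remark*}

\begin{remark*}
The strategy is that of Avila, Buff and Ch\'eritat \cite{ABC2}, which builds on \cite{ABC1,BC}. Between a good rotation number and a nearby one where linearization fails, an intermediate value argument gives them another good rotation number at which the conformal radius has dropped by a prescribed amount. They repeat this and pass to the limit. We make a real H\"older norm jump instead, and we study the high iterate near a rational number by averaging instead of sector renormalization. That KAM circles come extremely close to a separatrix whose splitting is very small is a known phenomenon, see \cite{N,T,KK}.
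\end{remark*}

\section{H\"older norms, intermediate values and the general construction}\label{sec:gen}

\subsection{Convergence of invariant circles}

\begin{lemma}\label{lem:cv}
Let $\Gamma_n$ and $\Gamma$ be minimal invariant circles of $F$ such that $u_n\to u$ uniformly. Then $\alpha_n\to\alpha$, and $h_n\to h$, $h_n^{-1}\to h^{-1}$ uniformly.
\end{lemma}
\begin{proof}
We have $g_n\to g$ uniformly, hence $\alpha_n\to\alpha$. Since $g$ is uniquely ergodic, the invariant probability measure of $g_n$ tends weakly to that of $g$. The distribution functions of these measures are $h_n^{-1}$ and $h^{-1}$. The latter is a homeomorphism, and the claims follow.
\end{proof}

We will use two consequences of Ascoli's theorem, for $s>0$ not an integer. The function $f\mapsto\|f\|_s$ is lower semi-continuous on $C^0$. A sequence that is bounded in $C^s$ and converges uniformly converges in $C^r$ for all $r<s$.

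\subsection{Circles of prescribed regularity}\label{sub:limit}

The two parts of Theorem~\ref{thm:main} are proved together. To a minimal circle we attach the function $f$ and the number $s_*$ defined by
\[f=u,\ s_*=1\ \text{ for part (1)},\qquad f=h-\id,\ s_*=0\ \text{ for part (2)}.\]

\begin{condition}\label{cond}
For every KAM circle $\Gamma$, every non-integer $s>s_*$ and every $M>0$, there is a sequence of KAM circles $\Gamma_k$ such that $u_k\to u$ in $C^1$ and
\[M<\inf_k\|f_k\|_s\leq\sup_k\|f_k\|_s<\infty.\]
\end{condition}

Let us deduce Theorem~\ref{thm:main} from Condition~\ref{cond}. Fix $s\in[s_*,\infty]$ and $0<\eps<\min h_0'$. If $s<\infty$, let $r_n=s$ and choose non-integers $s_n>s$ decreasing to $s$. If $s=\infty$, let $r_n=n$ and $s_n=n+1/2$.

\medskip\noindent\emph{The sequence of circles.}
We define KAM circles $\Gamma_n$ and nested closed neighborhoods $U_n$ of $(f_n,\alpha_n)$ in $C^0\times\R$, starting from $\Gamma_0$ and $U_0=C^0\times\R$. Apply Condition~\ref{cond} to $\Gamma_{n-1}$, $s_n$ and $M=(n!)^2$. By Lemma~\ref{lem:cv} the resulting functions tend to $f_{n-1}$ uniformly, hence in $C^{r_n}$. So one of the resulting circles, which we call $\Gamma_n$, is such that $(f_n,\alpha_n)$ is interior to $U_{n-1}$ and
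\[\|f_n-f_{n-1}\|_{r_n}+\|u_n-u_{n-1}\|_1+\|h_n-h_{n-1}\|_0+\|h_n^{-1}-h_{n-1}^{-1}\|_0<2^{-n}\eps.\]
By lower semi-continuity, and because $\alpha_n\notin\Q$, we can choose $U_n\subset U_{n-1}$ so that
\[(f,\alpha)\in U_n\implies\|f\|_{s_n}>(n!)^2\ \text{ and }\ n\alpha\notin\Z.\]

\medskip\noindent\emph{The limit circle.}
The functions $u_n$ converge in $C^1$ to a function $u$ with $\|u-u_0\|_1\leq\eps$. Its graph is invariant, with rotation number $\alpha=\lim\alpha_n$. The $h_n$ converge to a homeomorphism $h$ with $g(h(t))=h(t+\alpha)$. The pair $(f,\alpha)$ lies in every $U_n$. Hence $\alpha\notin\Q$, the circle is minimal, and $\|f\|_{s_n}>(n!)^2$ for all $n$.

If $s<\infty$, then $f\in C^s$. It is in no $C^{s'}$ with $s'>s$, for the norms $\|f\|_{s_n}$ would then be eventually bounded. If $s=\infty$, then $f\in C^\infty$. It is not analytic, for we would have $\|f\|_{s_n}\leq C^{n+1}(n+1)!$. Finally, in part (2) with $s=\infty$, the choice of $\eps$ gives $h'>0$. So $g$ is $C^\infty$, and so is $u$ by the twist condition.

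\subsection{The intermediate value argument}

Near a rational rotation number the true invariant circles leave gaps, so there is no continuous family of them along which to follow a norm. The next lemma, proved in Section~\ref{sec:proof}, provides a continuous family of curves, each of which is extremely close to a KAM circle.

\begin{lemma}[Main lemma: approaching a resonance]\label{lem:main}
Assume that $F$ is non-degenerate or quantitatively non-degenerate. Let $\Gamma$ be a KAM circle and $S\geq1$ an integer. For every convergent $p/q$ of $\alpha$ with $q$ large, there are $E_0\in(0,1/2)$ and a family of parameterized graphs
\[K_E(t)=\big(h_E(t),u_E(h_E(t))\big),\qquad E\in[E_0,1/2],\]
where $h_E$ lifts a circle diffeomorphism and $(h_E,u_E)$ depends continuously on $E$ in the $C^\infty$ topology, with the following properties as $q\to\infty$.
\begin{enumerate}
\item $u_E\to u$ in $C^1$, uniformly in $E$. Moreover $u_{1/2}\to u$ and $h_{1/2}\to h$ in $C^\infty$.
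\item $\|h_{E_0}-\id\|_s\to\infty$ for all $s>0$.
\item If $F$ is quantitatively non-degenerate, $\|u_{E_0}\|_s\to\infty$ for all $s>1$.
\item For every $E$ there are a KAM circle $\tilde\Gamma$ of $F$ and a lift $\chi$ of a circle diffeomorphism, with $|\chi(0)|\leq1$ and $\|\chi'-1\|_{S-1}\leq1/2$, such that
\[\|\tilde u-u_E\|_S+\|\tilde h-h_E\circ\chi\|_S\leq1/q.\]
\end{enumerate}
\end{lemma}

\begin{corollary}
Under the hypothesis of either part of Theorem~\ref{thm:main}, the corresponding Condition~\ref{cond} holds.
\end{corollary}
\begin{proof}
Take $S>s+1$, and let $f_E$ be $u_E$ or $h_E-\id$ according to the case. Composition with $\chi$ or $\chi^{-1}$ is bounded on $C^s$ uniformly in $\chi$. So by (4) there is $C$, depending only on $S$, such that
\[C^{-1}(1+\|f_E\|_s)\leq1+\|\tilde f\|_s\leq C(1+\|f_E\|_s).\]
Fix $M_1>\max(\|f\|_s,C(M+2))$. For large $q$ we have $\|f_{1/2}\|_s<M_1$ by (1), and $\|f_{E_0}\|_s>M_1$ by (2) or (3). Hence $\|f_E\|_s=M_1$ for some $E$. The KAM circle given by (4) for this $E$ satisfies $M+1\leq\|\tilde f\|_s\leq C(1+M_1)$. By (1) and (4), it tends to $\Gamma$ in $C^1$ as $q\to\infty$.
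\end{proof}

This proves Theorem~\ref{thm:main}, given the main lemma.

\section{Proof of the main lemma}\label{sec:proof}

In this section, $q$ is large and $o(1)$ refers to $q\to\infty$. The positive constants $c,C$ may change from line to line; they depend neither on $q$ nor on $E$. Holomorphic functions of $\theta$ are $1$-periodic, and all maps are real at real points.

\subsection{Reminder on normal forms and KAM theory}\label{sub:remind}

We use four classical results.

\medskip\noindent\textbf{(A) Birkhoff normal form} (see for instance \cite{K}). \emph{Let $\Gamma$ be a KAM circle and $N\geq2$. There are analytic area-preserving coordinates $(\theta,I)$ near $\Gamma$, in which $(\theta,0)$ is the point $(h(\theta),u(h(\theta)))$ and
\[F(\theta,I)=(\theta+\omega(I),I)+O(I^N).\]
Here $\omega$ is a real polynomial with $\omega(0)=\alpha$ and $\omega'(0)>0$.}

The last inequality comes from the formula for the torsion,
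\[\omega'(0)=\int_0^1\frac{\partial x'}{\partial y}\big(h(\theta),u(h(\theta))\big)\,\frac{d\theta}{h'(\theta)h'(\theta+\alpha)},\]
which is read in the coordinates $x=h(\theta)$, $y=u(x)+I/h'(\theta)$.

\medskip\noindent\textbf{(B) Averaging} (Neishtadt \cite{N}, Benettin and Giorgilli \cite{BG}). \emph{Let $D''\Subset D'\Subset D$ be domains of the form $\{|\Im\theta|<w,\ |Y|<r\}$ in $\C/\Z\times\C$. There are $c,C>0$ with the following property. Let $H$ be a real holomorphic exact symplectic map on $D$, with $\delta=\sup_D|H-\id|\leq c$. Then there is a real holomorphic Hamiltonian on $D'$ whose vector field differs from $H-\id$ by at most $C\delta^2$, and whose time-one map differs from $H$ by at most $Ce^{-c/\delta}$ on $D''$.}\footnote{The references deal with one-parameter families through the identity. A single map is put in such a family by scaling its generating function. By exactness this function is periodic in $\theta$, and so is the Hamiltonian, which is a polynomial in it and its derivatives.}

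\medskip\noindent\textbf{(C) Small twist theorem} (Moser \cite{M}). \emph{For every integer $S_1\geq1$ there are an integer $\ell$ and $\eta>0$ with the following property. Let $\beta\in\R$ and $0<\delta\leq1$. Consider a map
\[(t,r)\mapsto(t+\beta+\delta r,r)+R(t,r),\qquad\|R\|_\ell\leq\eta\delta,\]
defined on $\T\times[-1,1]$, such that every essential closed curve meets its image. Then it has an invariant curve $\tau\mapsto(\chi(\tau),r(\tau))$ with $\|\chi-\id\|_{S_1}\leq1/2$ and $\|r\|_{S_1}\leq2$. It acts on this curve by $\tau\mapsto\tau+\beta'$, where}
\begin{equation}\label{eq:dio}
\inf_{n\geq1}n^2\dist(n\beta',\Z)>0.
\end{equation}

\medskip\noindent\textbf{(D) Regularity theorem} (\cite{SZ}, and \cite{GL} for maps). \emph{There is an integer $S_0$ with the following property. If the rotation number of a minimal circle of a twist map satisfies \eqref{eq:dio}, and its hull function is a $C^{S_0}$ diffeomorphism, then it is a KAM circle.}

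The non-vanishing of the torsion, required in these references, follows from the formula above.

Note that $F$ has an invariant circle, so it is exact. In particular every essential closed curve meets its image under $F$, and under $F^q$.

\subsection{The iterate of order $q$}\label{sub:iter}

Fix the coordinates of (A) with $N=50$. They extend holomorphically to $|\Im\theta|\leq6w$, $|I|\leq w$, for some $w>0$. Since $|\alpha-p/q|\leq q^{-2}$, there is a real $I_*=O(q^{-2})$ with $\omega(I_*)=p/q$. Let
\[J=q\,\omega'(I_*)(I-I_*),\qquad H=F^q-(p,0).\]
For $|\Im\theta|\leq5w$ and complex $I=O(q^{-2})$, an induction on $j\leq q$ gives
\begin{equation}\label{eq:iter}
F^j(\theta,I)=\big(\theta+j\omega(I)+O(q^{-98}),\ I+O(q^{-99})\big).
\end{equation}
The orbit stays in the domain because $\Im\theta$ changes by $O(1/q)$.

For a real point with $|J|\leq q^{-2}$, the $x$-coordinate of the $j$-th iterate is therefore $h(\theta+jp/q)+O(q^{-2})$. For $0\leq j<q$ these numbers are at mutual distances at least $c/q$ in $\T$. So, \emph{if $F$ is quantitatively non-degenerate, \eqref{eq:qnd} holds at all real points with $|J|\leq q^{-2}$.}

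By \eqref{eq:iter} and Cauchy's estimates, on $|\Im\theta|\leq4w$, $|J|\leq q^{-2}$ we have
\[H(\theta,J)=(\theta+\nu(J),J)+O(q^{-95})\quad\text{in the $C^2$ norm},\]
where $\nu(0)=0$, $\nu'(0)=1$ and $\nu''=O(1/q)$. The equation stating that $H$ does not change $\theta$ thus has a holomorphic solution $J=a(\theta)=O(q^{-95})$. Use the coordinate $X=J-a(\theta)$. On $|\Im\theta|\leq3w$, $|X|\leq q^{-3}$, the map $H:(\theta,X)\mapsto(\theta',X')$ is $o(1)$-close to $(\theta+X,X)$ in the $C^2$ norm, and
\[H(\theta,0)=(\theta,b(\theta)),\qquad|b|\leq q^{-90}.\]
Let
\[\mu=\max_\T|b|.\]
We have $\mu>0$. Otherwise $X=0$ would be an analytic curve of fixed points of $H$, along which $\tr DH=2$, and both non-degeneracy hypotheses forbid this. We have no lower bound on $\mu$, so we choose the scale in terms of $\mu$ itself:
\[\sigma=\mu^{1/5}\leq q^{-18},\qquad X=\sigma Y.\]

By the three lines theorem, $|b|\leq\mu^{1/2}$ on $|\Im\theta|\leq3w/2$. Hence $b'=O(\mu^{1/2})$ on $|\Im\theta|\leq w$. Since $\det DH=1$, we have $\partial_XX'=1+b'\,\partial_X\theta'=1+O(\mu^{1/2})$ along $X=0$. As $\mu^{1/2}=o(\sigma^2)$, Taylor's formula gives, on $|\Im\theta|\leq w$, $|Y|\leq4$,
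\begin{equation}\label{eq:H}
\theta'=\theta+(1+o(1))\,\sigma Y,\qquad Y'=Y+b(\theta)/\sigma+o(\sigma)Y,
\end{equation}
with $b/\sigma=o(\sigma)$.

\subsection{Averaging}\label{sub:av}

Apply (B) to \eqref{eq:H} and divide the Hamiltonian by $\sigma$. Up to an additive constant we get a holomorphic function
\[\cH(\theta,Y)=Y^2/2+o(1)\quad\text{on}\quad|\Im\theta|\leq w/2,\ |Y|\leq3.\]
The time-$\sigma$ map $\Phi$ of $\dot\theta=\partial_Y\cH$, $\dot Y=-\partial_\theta\cH$ satisfies, for each fixed $\ell$,
\begin{equation}\label{eq:err}
\|H-\Phi\|_\ell\leq e^{-c/\sigma}\quad\text{on }\T\times[-2,2].
\end{equation}

Let $Y=m(\theta)=o(1)$ be the solution of $\partial_Y\cH=0$, and let $V(\theta)=\cH(\theta,m(\theta))$. We choose the additive constant so that
\[\max_\T V=V(\theta_*)=0.\]
Taylor's formula at $Y=m(\theta)$ gives $\cH=V(\theta)+Z^2/2$, with $Z=Y+o(1)$ holomorphic. We write the inverse change of variable as $Y=\cY(\theta,Z)$. On $|\Im\theta|\leq w/3$, $|Z|\leq2$, the functions $V$ and $\cY-Z$ tend to $0$ with all their derivatives. In particular $|V''|\leq1$. Since $V\leq0$ on $\R$, this implies
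\begin{equation}\label{eq:glaeser}
V'^2\leq-2V\quad\text{on }\T.
\end{equation}

\begin{lemma}\label{lem:v}
Let $v=-\min_\T V$. Then $v\geq\mu^2/2$. With $L=\log(1/v)$, we have
\[1\leq L\leq C\log(1/\sigma),\qquad|V'|\leq CLv,\qquad|V''|\leq CL^2v\quad\text{on }\T.\]
\end{lemma}
\begin{proof}
Choose $\theta_0\in\T$ with $|b(\theta_0)|=\mu$, and let $z=(\theta_0,m(\theta_0))$. By \eqref{eq:H}, the absolute values of the two components of $H(z)-z$ add up to at least $\mu/\sigma$. The vector field at $z$ is $(0,-V'(\theta_0))$, so $|\Phi(z)-z|\leq C\sigma|V'(\theta_0)|$. With \eqref{eq:err} we get $|V'(\theta_0)|\geq c\mu/\sigma^2\geq\mu$. Hence $v\geq\mu^2/2$ by \eqref{eq:glaeser}.

We have $|V|\leq v$ on $\R$ and $|V|\leq1$ on $|\Im\theta|\leq w/3$. By the three lines theorem, $|V|\leq Cv$ on $|\Im\theta|\leq1/L$. We conclude by Cauchy's estimates.
\end{proof}

\subsection{The family of curves and the proof of (1)}

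Let
\[E_0=\exp(-\sigma^{-1/2}).\]
This number is smaller than any fixed power of $\sigma$, while the error in \eqref{eq:err} is smaller than any fixed power of $E_0$. For $E\in[E_0/2,1]$ consider the component of the level set $\cH=E$ given by
\[Z=Z_E(\theta)=\sqrt{2(E-V(\theta))}\in[\sqrt{E_0},3/2].\]
On it $\dot\theta=Z/\cY_Z$, where subscripts of $\cY$ denote partial derivatives. It is thus a periodic orbit of the flow. Its period satisfies
\begin{equation}\label{eq:P}
P(E)=\int_0^1\frac{\cY_Z}{Z_E}\,d\theta,\qquad
P'(E)=\int_0^1\frac{Z_E\cY_{ZZ}-\cY_Z}{Z_E^3}\,d\theta\leq-\frac14.
\end{equation}
Let $t$ be the time along this orbit, counted from $\theta=0$ and divided by $P(E)$. We define $K_E(t)$ as the corresponding point in the coordinates $(x,y)$. In the coordinates $(t,E)$,
\begin{equation}\label{eq:Phi}
\Phi(t,E)=(t+\sigma/P(E),E).
\end{equation}

In the coordinates $(\theta,I)$, which do not depend on $q$, the curve is the graph of
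\begin{equation}\label{eq:IE}
I_E(\theta)=I_*+\frac{a(\theta)+\sigma\cY(\theta,Z_E(\theta))}{q\,\omega'(I_*)}.
\end{equation}
By \eqref{eq:glaeser}, $|Z_E'|=|V'|/Z_E\leq1$. So $I_E\to0$ in $C^1$, uniformly in $E$. The curve is therefore the graph of a function $u_E(x)$, and $u_E\to u$ in $C^1$. For $E=1/2$ we have $Z_E\to1$ in $C^\infty$, hence $I_E\to0$ and $t-\theta\to0$ in $C^\infty$. This proves (1).

\subsection{Proof of (2)}

We show that the orbit of energy $E_0$ crosses a fairly long arc in a tiny fraction of its period.

By Lemma~\ref{lem:v}, $-V\geq v/2$ on an interval of length $c/L$ around a minimum of $V$. There $Z_{E_0}\geq\sqrt v$, so the orbit crosses this interval in time at most $C/(L\sqrt v)$. The same lemma gives $-V(\theta_*+\xi)\leq CL^2v\xi^2$. Hence $Z_{E_0}(\theta_*+\xi)\leq CL\sqrt v\,\xi$ for $\xi\geq\sqrt{E_0/v}$, and
\[P(E_0)\geq\frac c{L\sqrt v}\int_{\sqrt{E_0/v}}^1\frac{d\xi}\xi\geq\frac{c\,\sigma^{-1/2}}{L\sqrt v}.\]
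So $h_{E_0}$ increases by at least $c/L$ on an interval of length at most $C\sigma^{1/2}$. For $0<s<1$ we obtain
\[\|h_{E_0}-\id\|_s\geq\frac{c\,\sigma^{-s/2}}{\log(1/\sigma)}-1\longrightarrow\infty.\]
The case $s\geq1$ follows.

\subsection{Proof of (3)}

We show that the slope of the curve of energy $E_0$ changes abruptly near the equilibrium $z_*=(\theta_*,m(\theta_*))$.

Write $V''(\theta_*)=-\lambda^2$ with $0\leq\lambda\leq1$. The Hessian determinant of $\cH$ at $z_*$ is $-\lambda^2(1+o(1))$. Hence
\[0\leq\tr D\Phi(z_*)-2=2\cosh\big(\sigma\lambda(1+o(1))\big)-2\leq\lambda^2.\]
This trace does not depend on the coordinates, since $\Phi(z_*)=z_*$. Returning to the coordinates $(x,y)$ multiplies the error in \eqref{eq:err}, for $\ell=1$, by at most $\sigma^{-C}$. By Section~\ref{sub:iter} we may apply \eqref{eq:qnd} at $z_*$, and we get
\[\lambda^2\geq e^{-q^6}-\sigma^{-C}e^{-c/\sigma}.\]
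Since $\sigma^{-1/2}\geq q^9$, it follows that $\lambda\geq e^{-q^6}$ and that $\lambda=E_0^{o(1)}$.

Let $d=\sqrt{E_0}/\lambda=E_0^{1/2+o(1)}$. Then
\[V(\theta_*\pm d)=-E_0/2+O(d^3),\qquad V'(\theta_*\pm d)=\mp\lambda^2d+O(d^2),\]
and therefore
\[Z_{E_0}'(\theta_*\pm d)=\pm(1+o(1))\,\lambda/\sqrt3.\]
Differentiate \eqref{eq:IE}. The terms $a'$ and $\cY_\theta(\theta,Z_{E_0}(\theta))$ vary by $O(d)$ between these two points, and $\cY_Z=1+o(1)$. So
\[I_{E_0}'(\theta_*+d)-I_{E_0}'(\theta_*-d)\geq c\,\sigma\lambda/q-Cd=E_0^{o(1)}.\]
This proves $\|I_{E_0}\|_s\to\infty$ for all $s>1$. The graphs of $I_{E_0}$ and $u_{E_0}$ correspond under a fixed analytic change of coordinates, and they tend to $\Gamma$ in $C^1$. A bound on $\|u_{E_0}\|_s$ along a subsequence would thus give one on $\|I_{E_0}\|_s$. This proves (3).

\subsection{Proof of (4)}

Let $S_1=\max(S,S_0)+1$, and let $\ell,\eta$ be given by (C).

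We have $Z_E\geq\sqrt{E_0}$, $1/2\leq P(E)\leq2/\sqrt{E_0}$ and $q\leq1/\sigma\leq1/E_0$. The formulas above then show the following on $\T\times[E_0/2,1]$. Up to any fixed order, the derivatives of $1/P$, of the map $(t,E)\mapsto K_E(t)$, of its inverse, and of $h_E^{-1}$ are bounded by a fixed power of $1/E_0$. Moreover, by \eqref{eq:P}, the twist in \eqref{eq:Phi} satisfies
\[\kappa(E):=-\sigma P'(E)/P(E)^2\geq E_0^2.\]

Fix $E\in[E_0,1/2]$. On a thin annulus write the energy as $E+E_0^Ar$ with $|r|\leq1$. Here $A$ is a large constant, on which the exponents $C$ below do not depend. Let $\delta=\kappa(E)E_0^A\in[E_0^{A+2},1]$. By \eqref{eq:err} and \eqref{eq:Phi},
\[H(t,r)=(t+\sigma/P(E)+\delta r,\ r)+R(t,r),\]
with
\[\|R\|_\ell\leq E_0^{2A-C}+E_0^{-A-C}e^{-c/\sigma}.\]
If $A>C+2$, this is less than $\eta\delta$ for large $q$. So (C) gives an $H$-invariant curve $\tilde\Gamma$, parameterized by $\tau\mapsto(\chi(\tau),r(\tau))$. In terms of $t=\chi(\tau)$, it is the curve
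\[t\mapsto K_{E+E_0^Ar(\chi^{-1}(t))}(t),\]
which is $E_0^{A-C}$-close to $K_E$ in $C^{S_1}$. For $A$ large enough it is therefore the graph of a function $\tilde u$, its first coordinate $\tilde h(\tau)$ is a $C^{S_1}$ diffeomorphism, and
\[\|\tilde u-u_E\|_S+\|\tilde h-h_E\circ\chi\|_S\leq E_0^{A-C}\leq1/q.\]

It remains to see that $\tilde\Gamma$ is a KAM circle of $F$. The curves $\tilde\Gamma$ and $F(\tilde\Gamma)$ meet, and both are minimal sets of $F^q$. So they are equal. In the parameter $\tau$, the map $F$ commutes with the irrational rotation of angle $\beta'$, so it is a rotation. Its angle $(p+\beta')/q$ satisfies \eqref{eq:dio}, and (D) applies.

Finally we translate $\tau$ so that $\tilde h(0)=0$. Since $h_E(0)=o(1)$, we then have $|\chi(0)|\leq1$. The proof of Lemma~\ref{lem:main} is complete.

\appendix

\section{Non-degenerate maps of standard type}\label{app:nd}

Along an orbit of the lift of $F_\phi$ we have $y_j=x_j-x_{j-1}$ and
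\begin{equation}\label{eq:FK}
\phi(x_j)=x_{j+1}-2x_j+x_{j-1}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:nd} (1)]
We use the following case of a theorem of Ax \cite{Ax}. Let $z_1,\ldots,z_r$, with $r\geq1$, be holomorphic germs in one variable that are $\Q$-linearly independent modulo constants. Then $\C(z_1,\ldots,z_r,e^{z_1},\ldots,e^{z_r})$ has transcendence degree at least $r+1$ over $\C$.

An analytic curve of periodic points would contain an arc with a common period $q$, by Baire's theorem. This gives germs $x_j(t)$, not all constant, satisfying \eqref{eq:FK} and $x_{j+q}=x_j+p$. Extract from them a basis $x_{j_1},\ldots,x_{j_r}$ of their $\Q$-span modulo constants. The field $\C(x_{j_1},\ldots,x_{j_r})$ contains every $x_j$, hence every $\phi(x_j)$. Now $\phi(x_j)$ is a non-constant Laurent polynomial in $e^{2\pi ix_j}$, so $e^{2\pi ix_j}$ is algebraic over this field. For $z_k=2\pi ix_{j_k}$ the transcendence degree is thus at most $r$, a contradiction.
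\end{proof}

For the second part we combine interpolation with a discretization of periodic orbits, in the spirit of Kaloshin and Hunt \cite{KH}.

\begin{proof}[Proof of Proposition~\ref{prop:nd} (2)]
Almost surely $\phi-\phi_0$ is entire, so $\|\phi\|_2\leq q$ for large $q$. Let $B_q$ be the event that $\|\phi\|_2\leq q$ and that \eqref{eq:qnd} fails at some point $z$ as in Definition~\ref{def:nd}. By the Borel--Cantelli lemma, it is enough to show that the probabilities of the $B_q$ are summable. Let $\eps=e^{-q^6}$ and
\[Q(v_0,\ldots,v_{q-1})=\tr\left[\begin{pmatrix}1+v_{q-1}&1\\v_{q-1}&1\end{pmatrix}\cdots\begin{pmatrix}1+v_0&1\\v_0&1\end{pmatrix}\right]-2,\]
so that $\tr DF_\phi^q(z)-2=Q(\phi'(x_0),\ldots,\phi'(x_{q-1}))$.

\smallskip\noindent\emph{Discretization.}
Fix an $\eps$-dense subset of $\T$ with at most $2/\eps$ points. Suppose that $B_q$ occurs, and replace $x_0,\ldots,x_{q-1}$ by nearest points $\xi_0,\ldots,\xi_{q-1}$ of this set. They are at mutual distances at least $q^{-2}/2$. Taking indices modulo $q$, we get from \eqref{eq:FK} and $\|\phi\|_2\leq q$ that
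\begin{equation}\label{eq:bad}
\begin{gathered}
\dist\big(\phi(\xi_j)-\xi_{j+1}+2\xi_j-\xi_{j-1},\Z\big)\leq2q\eps\quad\text{for all }j,\\
|Q(\phi'(\xi_0),\ldots,\phi'(\xi_{q-1}))|\leq e^{q^2}\eps.
\end{gathered}
\end{equation}
Fix such a $q$-tuple and consider the Gaussian vector $W=(\phi(\xi_j),\phi'(\xi_j))_j\in\R^{2q}$.

\smallskip\noindent\emph{The density of $W$.}
Take data $(A_j,A'_j)_j$ in the unit ball of $\R^{2q}$. By Hermite interpolation there is a polynomial $T$ of degree less than $2q$ such that $e^{2\pi ix}T(e^{2\pi ix})$ has value $A_j$ and derivative $A'_j$ at each $\xi_j$. The interpolation formula bounds it by $q^{Cq}$ on $\R$. Its real part interpolates the same data and has frequencies in $[1,2q]$. It corresponds to coefficients $(a_n,b_n)$ of Euclidean norm at most $e^{6q^2}$, for large $q$. So all the singular values of the linear part of $(a_n,b_n)\mapsto W$ are at least $e^{-6q^2}$, and $W$ has a density bounded by $e^{12q^3}$.

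\smallskip\noindent\emph{The volume of the bad set.}
On $B_q$ we have $W\in[-q,q]^{2q}$. The first line of \eqref{eq:bad} confines each $\phi(\xi_j)$ to a set of length at most $16q^2\eps$. The part of highest degree of $Q$ is $v_0\cdots v_{q-1}$. So on each line parameterized with velocity $(1,\ldots,1)$, $Q$ is a monic polynomial of degree $q$, and the inequality $|Q|\leq e^{q^2}\eps$ confines the parameter to a set of length at most $2qe^{q-q^5}$. By Fubini's theorem, the second line of \eqref{eq:bad} confines $(\phi'(\xi_j))_j$ to a set of volume at most $(4q)^qe^{q-q^5}$.

\smallskip
Summing over the $q$-tuples, the probability of $B_q$ is at most
\[(2/\eps)^q\,e^{12q^3}\,(16q^2\eps)^q\,(4q)^q\,e^{q-q^5}\leq e^{-q^5/2}\]
for large $q$.
\end{proof}

Taking $\phi_0=0$, the function $\phi$ is entire, and with positive probability it is as small as we like in a given strip. With Theorem~\ref{thm:main}~(1), this gives the first point of Corollary~\ref{cor:main}.

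\section{Analytic circles of entire maps}\label{app:entire}

The next proposition completes the proof of the second point of Corollary~\ref{cor:main}. The idea of continuing an invariant curve to a Riemann surface on which the map acts is found in \cite{U} and \cite{I}.

\begin{proposition}
Let $\phi$ be entire and let $\Gamma$ be a minimal invariant circle of $F_\phi$. If $\Gamma$ is analytic near one of its points, then its hull function is analytic.
\end{proposition}
\begin{proof}
The set of points near which $\Gamma$ is analytic is open and invariant. By minimality it is all of $\Gamma$.

Consider the set of germs of non-singular complex curves in $\C/\Z\times\C$, with the topology in which the germs of any given curve form an open set. It is Hausdorff by the identity principle, and its components are Riemann surfaces. Let $\Sigma$ be the component that contains the complexified germs of $\Gamma$, and regard $\Gamma$ as an analytic curve in $\Sigma$. Since $F_\phi$ is a biholomorphism of $\C/\Z\times\C$, it induces an automorphism of $\Sigma$ that preserves $\Gamma$.

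The function $e^{2\pi ix}$ is not constant on $\Sigma$, so $\Sigma$ is not compact. If $\Sigma$ is hyperbolic, the automorphism preserves the Poincar\'e metric. If $\Sigma\simeq\C^*$, it preserves $|dz/z|$. If $\Sigma\simeq\C$, it is affine and preserves a closed curve, so it preserves $|dz|$. In all cases $\Gamma$ carries an invariant analytic length element. The normalized arc length conjugates $g$ analytically to a rotation.
\end{proof}

\end{document}
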